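\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\sa}{\langle}
\newcommand{\da}{\rangle}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tu}{\mathcal T}
\newcommand{\B}{\mathcal B}

\begin{document}

\title[Eigenfunctions without conjugate points]{Sharp $L^q$ estimates for eigenfunctions on manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

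\begin{abstract}
We prove sharp logarithmic improvements of Sogge's $L^q$ estimates, at and below the critical exponent, on every compact manifold without conjugate points. We also characterize the compact manifolds on which the subcritical estimates can be improved at all.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}\label{S:intro}

A fundamental theorem of Sogge \cite{So1} bounds the spectral projections of a compact Riemannian manifold $(M,g)$ without boundary, of dimension $n\ge2$. With $m=n-1$, $P=\sqrt{-\Delta_g}$ and $\Pi_{\la,\delta}=\mathbf 1_{[\la,\la+\delta]}(P)$, it states that for $\la\ge2$
\begin{equation}\label{sogge}
\|\Pi_{\la,1}\|_{2\to q}\le C\la^{\mu(q)},\qquad \mu(q)=\frac m2\Big(\frac12-\frac1q\Big),\qquad 2\le q\le q_c=\frac{2(m+2)}m .
\end{equation}
There is a companion estimate for $q>q_c$. Both are optimal on every manifold, so better bounds for eigenfunctions require a shorter spectral window and a geometric hypothesis. Since the work of B\'erard \cite{Be}, the standard window has length $1/\log\la$, and the natural hypothesis is the absence of conjugate points.

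Above the critical exponent this hypothesis is known to yield the gain $(\log\la)^{-1/2}$, see \cite{Be,Bon,HT,CG}. For $2<q\le q_c$, all the improvements that we know of for the whole spectrum assume nonpositive sectional curvature. The strongest are the optimal ones of Huang and Sogge \cite{HS}. In this paper we settle the question of whether the sign of the curvature is needed: it is not, and the exponents are unchanged. Three features of the problem should be kept in mind.

\begin{itemize}
\item[(i)] The enemy in this range is concentration along a geodesic. One must show that beams disperse, uniformly over all geodesics.
\item[(ii)] In nonpositive curvature, comparison theorems give the Euclidean rate of dispersion at every time. Without conjugate points we know of no pointwise decay rate.
\item[(iii)] At $q=q_c$ there is no room: a decay rate that holds only on average does not give the sharp exponent by the usual dyadic interpolation.
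\end{itemize}

\medskip
\noindent\textbf{Main assumption.} Except in Theorem C and its proof, we work under the condition

\medskip
\noindent\quad\textbf{(H)}\qquad \emph{no geodesic of $(M,g)$ has conjugate points.}
\medskip

Fix a unit speed geodesic $\gamma$ and a parallel orthonormal frame of its normal bundle. Let $R(t)$ be the $m\times m$ curvature matrix, and let $Y(t,s)$ solve
\begin{equation}\label{jacobi}
\partial_t^2Y+R(t)Y=0,\qquad Y(s,s)=0,\qquad \partial_tY(s,s)=I .
\end{equation}
We call $V(t,s)=|\det Y(t,s)|$ the \emph{volume function} of $\gamma$. The name, and the point of view, come from the work of Buseghin and Garofalo \cite{BG}. They derive Strichartz estimates for Schr\"odinger equations with a real drift from the determinant of a controllability Gramian. As we explain in Section \ref{S:mot}, under \textbf{(H)} the profile of a beam along $\gamma$ solves such an equation, with a time-dependent drift, and $V$ is the normalized determinant of its Gramian.

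\begin{definition}
Let $2<q\le q_c$. The pair $(r,q)$ is \emph{admissible} if $\frac2r=m(\frac12-\frac1q)$, that is, $\frac1r=\mu(q)$. In this case $q_c\le r<\infty$.
\end{definition}

\medskip
\noindent\textbf{Theorem A.} \emph{Assume \textbf{\emph{(H)}}, and let $(r,q)$ be admissible. There exist $c_0,C>0$ such that for $\la\ge2$ and every $f$ in the range of $\Pi_{\la,1}$}
\begin{equation}\label{stri}
\Big(\int_0^{c_0\log\la}\|e^{-itP}f\|_{q}^r\,dt\Big)^{1/r}\le C\la^{\mu(q)}\|f\|_2 .
\end{equation}
\emph{Consequently,}
\begin{equation}\label{mainA}
\|\Pi_{\la,1/\log\la}\|_{2\to q}\le C\Big(\frac{\la}{\log\la}\Big)^{\mu(q)},\qquad 2<q\le q_c .
\end{equation}

\medskip
\noindent The estimate \eqref{mainA} is attained on flat tori. For chaotic geodesic flows it improves as follows.

\medskip
\noindent\textbf{Theorem B.} \emph{Suppose that the geodesic flow is Anosov, and let $2<q\le q_c$. Then \eqref{stri} holds with $r=2$, and}
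\begin{equation}\label{mainB}
\|\Pi_{\la,1/\log\la}\|_{2\to q}\le C\la^{\mu(q)}(\log\la)^{-1/2}.
\end{equation}

\medskip
\noindent This is optimal on every such manifold. It was proved in \cite{HS} for strictly negative curvature.

Our last result allows conjugate points. Call a closed geodesic \emph{stable} if the integer powers of its linearized Poincar\'e map are bounded. Such geodesics carry Gaussian beams which saturate \eqref{sogge}. We show that they are the only obstruction.

\medskip
\noindent\textbf{Theorem C.} \emph{Let $(M,g)$ be any compact manifold without boundary, and let $2<q<q_c$. The following are equivalent:}
\begin{itemize}
\item[(i)] \emph{no closed geodesic is stable;}
\item[(ii)] $\|\Pi_{\la,\delta(\la)}\|_{2\to q}=o(\la^{\mu(q)})$ \emph{as $\la\to\infty$, whenever $\delta(\la)\to0$.}
\end{itemize}

\subsection{The size of the volume function}
Theorems A and B correspond to the two lower bounds in the next result.

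\begin{theorem}\label{T:V}
\emph{(A)} Assume \textbf{\emph{(H)}}. For every geodesic and every $s_0\in\R$ there is a smooth function $\tau$ on $(s_0,\infty)$, with $\tau'>0$, such that
\begin{equation}\label{HA}
V(t,s)\ge\Big(\frac{|\tau(t)-\tau(s)|}{\sqrt{\tau'(t)\tau'(s)}}\Big)^m,\qquad t,s>s_0 .
\end{equation}
\emph{(B)} If the geodesic flow is Anosov, then \textbf{\emph{(H)}} holds and, uniformly over all geodesics,
\begin{equation}\label{HB}
V(t,s)\ge c\,e^{c|t-s|},\qquad |t-s|\ge1 .
\end{equation}
\end{theorem}

We have no useful control on the growth of the clock $\tau$, and none is needed. The Hardy--Littlewood--Sobolev inequality is invariant under precisely the change of time which appears in \eqref{HA}. This is how we overcome (ii) and (iii).

\subsection{Description of the paper}
Section \ref{S:mot} explains the role of the drift and records our debts to earlier work. Section \ref{S:wave} contains a dispersive estimate and a bilinear estimate for the wave group. Theorems A, B and C are proved in Sections \ref{S:A}, \ref{S:B} and \ref{S:C}. Theorem \ref{T:V} is proved in Section \ref{S:vol}, which is independent of the preceding ones. Section \ref{S:ex} gives examples, and Section \ref{S:app} states the known analytic results that we use.

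\subsection{Notation}
After rescaling $g$, we assume that the injectivity radius exceeds $100$. We may also take $\la$ large. We identify vectors and covectors, and write $\varphi_t$ for the flow of $|\xi|_g$ on $T^*M\setminus0$. Distances in $T^*M$ refer to a fixed smooth metric. The $\varrho$-neighborhood of a geodesic segment $\gamma$ is $\Tu_\varrho(\gamma)\subset M$, and $N_\theta(\gamma)\subset T^*M$ is the $\theta$-neighborhood of the set of vectors $\pm\dot\gamma$. A star denotes the adjoint.

We fix a real even $\sigma\in\mathcal S(\R)$, with $\sigma\ge1$ on $[-1,1]$ and $\supp\hat\sigma\subset(-1,1)$, and set
\[
\Sigma=\sigma(P-\la)=\frac1{2\pi}\int\hat\sigma(t)e^{it(P-\la)}dt .
\]
By \eqref{sogge}, $\|\Sigma\|_{2\to q}\lesssim\la^{\mu(q)}$. The symbol class $S$ and the phrase \emph{localized in} are defined in Section \ref{S:app}.

\section{Motivation and context}\label{S:mot}

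\subsection{Beams and the drift}
Let $(s,y)\in\R\times\R^m$ be Fermi coordinates along $\gamma$. In them $g_{ss}=1-\sa R(s)y,y\da+O(|y|^3)$, and the other coefficients of $g$ are Euclidean up to $O(|y|^2)$. Hence the beam $\Phi=\la^{m/4}e^{i\la s}\phi(s,\la^{1/2}y)$, with a smooth and rapidly decaying profile $\phi(s,z)$, satisfies on bounded intervals of $s$
\begin{equation}\label{beam}
(\Delta_g+\la^2)\Phi=\la^{1+m/4}e^{i\la s}(\mathcal L\phi)(s,\la^{1/2}y)+O_{L^2}(\la^{1/2}),\qquad
\mathcal L=2i\partial_s+\Delta_z-\sa R(s)z,z\da .
\end{equation}
Under \textbf{(H)} the matrix $Z=Y(\cdot,s_0)$ is invertible on $(s_0,\infty)$, and $B=-Z'Z^{-1}$ is symmetric. The substitution $\phi=e^{-i\sa Bz,z\da/2}(\det Z)^{-1/2}v$ turns $\mathcal L\phi=0$ into
\begin{equation}\label{drift}
\partial_sv-\tfrac i2\Delta_zv-\sa B(s)z,\nabla v\da=0 .
\end{equation}
The curvature has disappeared, and a real drift has taken its place. Up to a constant factor, the controllability Gramian of \eqref{drift} on $[s,t]$ is $Z(s)Q(t,s)Z(s)^\star$, where
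\begin{equation}\label{gram}
Q(t,s)=\int_s^t\big(Z^\star Z\big)^{-1}(t')\,dt' .
\end{equation}
By Lemma \ref{L:gram} below, its determinant equals $V(t,s)\exp\int_s^t\tr B$. Thus Hypothesis (A) of \cite{BG}, with dimension $D=m$, would read $V(t,s)\gtrsim|t-s|^m$. This is what nonpositive curvature provides. The inequality \eqref{HA} is the same hypothesis in an intrinsic time, and it holds under \textbf{(H)} alone.

\subsection{Background}
In nonpositive curvature, qualitative gains for $q<q_c$ go back to \cite{SZ}, and logarithmic ones to \cite{BS2}. The critical exponent was reached in \cite{So3,BS3}, and the powers of the logarithm were improved in \cite{BHS} and made sharp in \cite{HS}. We follow these papers in splitting a function according to its height, a device that originates in \cite{Bo}, and in reducing to thin tubes in phase space. Our reduction uses the broad--narrow alternative of \cite{BoG} and the Kakeya--Nikodym theorem of \cite{BS1}.

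The integral \eqref{gram} is classical in the theory of Jacobi fields, see \cite{Eb}. Its combination with the concavity of the determinant is a step in the Berger--Kazdan inequality \cite{BK}, and the bound $V\ge c$ is due to Bonthonneau \cite{Bon}. What is new here is the use of \eqref{HA} as a dispersive estimate.

Theorem C is a counterpart for small $q$ of the dynamical conditions for maximal sup-norm growth in \cite{STZ}. On surfaces, Sogge \cite{So2} showed that concentration can only take place along closed geodesics. The implication (ii)$\Rightarrow$(i) is the classical construction of Gaussian beams \cite{Ra}.

\section{The wave group}\label{S:wave}

Let $0<\eta<1/10$ and $T=c_0\log\la$. Finitely many factors $e^{CT}$ will occur, with $C$ depending only on $(M,g)$. We take $c_0\le1$ so small that each of them is at most $\la^{\eta/10}$.

Let $\theta_1=\la^{-\eta/2}$. Given a geodesic $\gamma$ and $t\in\R$, choose a symbol $\chi_t$, smooth at scale $\theta_1$, which equals $1$ on the $\theta_1$-neighborhood of $\{\dot\gamma(t'):|t'-t|\le2\}$ and is supported in its $2\theta_1$-neighborhood. By \eqref{kernel}, the operators $X_t=\Op(\chi_t)$ are uniformly bounded on every $L^p$.

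\begin{lemma}[Dispersive estimate]\label{L:disp}
Assume \textbf{\emph{(H)}}. For $10\le|t-s|\le T$,
\begin{align}
\|\Sigma^2e^{-i(t-s)P}\|_{1\to\infty}&\lesssim\la^{m/2}e^{CT},\label{crude}\\
\|X_t\Sigma^2e^{-i(t-s)P}X_s^\star\|_{1\to\infty}&\lesssim\la^{m/2}V(t,s)^{-1/2}.\label{disp}
\end{align}
\end{lemma}

\begin{proof}
Taking adjoints, we may assume $t>s$. We use the parametrix \eqref{had} at time $t-s$. It has $O(e^{CT})$ terms, and $V\ge c$ in each of them by Lemma \ref{L:V}. This gives \eqref{crude}.

For \eqref{disp} we discard $X_s^\star$, which is bounded on $L^1$, and apply $X_t$ to \eqref{had} in the variable $x$. Each term has the form $\la^{m/2}e^{i\la d}a$, where $|\nabla^2d|\le C$ and $|a|+|\nabla a|\lesssim e^{CT}$ by Lemma \ref{L:V}. Taylor's formula and \eqref{kernel} give
\[
X_t(e^{i\la d}a)(x)=e^{i\la d}\chi_t(x,\nabla d)\,a(x)+O(\la^{-1}\theta_1^{-2}e^{CT}).
\]
The total error, including the remainder in \eqref{had}, is $O(\la^{(m-1)/2}e^{CT})$. This is acceptable, since $V(t,s)\lesssim e^{CT}$.

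Consider the lifts $\tilde y$ for which $\chi_t(x,\nabla d)a(x)\ne0$. They are joined to $\tilde x$ by geodesics whose directions at $\tilde x$ differ by $O(\theta_1)$ and whose lengths differ by at most $4$. They thus lie in a set of diameter $4+O(e^{CT}\theta_1)$, so there is at most one. Its geodesic has length $d\in[t-s-2,t-s+2]$, and arrives with velocity $O(\theta_1)$-close to $\dot\gamma(t')$ for some $|t'-t|\le2$. By Lemma \ref{L:V},
\[
V(\tilde x,\tilde y)=V(t',t'-d)+O(e^{CT}\theta_1)\gtrsim V(t,s).\qedhere
\]
\end{proof}

The remaining results of this section hold on any compact manifold. We fix $\B=\Op(b)$, where $b$ is independent of $\la$ and has such small support that any two covectors in $\supp b$ form an acute angle in a common chart. The operator $\B$ is uniformly bounded on every $L^p$.

\begin{lemma}\label{L:tube}
Let $\gamma$ be a geodesic segment of length at most $10$, and let $\gamma'$ be its extension by $1$ at both ends. Let $\la^{-1/3}\le\varrho\le\la^{-1/6}$ and $\theta=\la^{1/12}\varrho$. Suppose that $\chi\in S$ equals $1$ on $N_\theta(\gamma')$. Then
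\[
\|(I-\Op(\chi))\B\Sigma h\|_{L^2(\Tu_\varrho(\gamma))}^2\lesssim\la^{-1/12}\|h\|_2^2,
\]
and the same is true without $\B$.
\end{lemma}

\begin{proof}
Insert a smooth cutoff to the tube and use that the range of $\Sigma$ is localized in $S^*M$. It then suffices to estimate $\Op(a)\Sigma$, where $a\in S$ is supported in the set $E$ of covectors over $\Tu_{2\varrho}(\gamma)$ which form an angle $\gtrsim\theta$ with $\pm\dot\gamma$.

In Fermi coordinates every geodesic satisfies $|y''|\le C|y|$. If it lies in $E$ at time $t_0$, then $|y(t_0)|\le2\varrho$ and $|y'(t_0)|\gtrsim\theta$. It is therefore outside $\Tu_{2\varrho}(\gamma)$ for $C\varrho/\theta\le|t-t_0|\le c$. Hence each trajectory spends a time $O(\varrho/\theta)$ in $E$ during $|t|\le1$. By Cauchy--Schwarz,
\[
\|\Op(a)\Sigma h\|_2^2\lesssim\Big\sa\int_{-1}^1e^{-itP}\Op(a)^\star\Op(a)e^{itP}dt\;h,h\Big\da .
\]
By Egorov's theorem the symbol of this integral is bounded in $(\varrho/\theta)S$, and $\varrho/\theta=\la^{-1/12}$.
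\end{proof}

\begin{proposition}[Bilinear estimate]\label{P:bil}
There exists $\epsilon>0$ such that the following holds for large $\la$. Let $\|h_1\|_2,\|h_2\|_2\lesssim1$. Suppose that $\Sigma h_1$ and $\Sigma h_2$ are localized in sets $\Gamma_1$ and $\Gamma_2$ at distance at least $\la^{-\epsilon}$. Then the functions $v_j=\B\Sigma h_j$ satisfy
\[
\big|\{x:\min(|v_1(x)|,|v_2(x)|)\ge\la^{m/4-\epsilon}\}\big|\le\la^{-m/2-\epsilon}.
\]
\end{proposition}

\begin{proof}
Let $p,\vartheta$ be as in Theorem \ref{T:KN}, and choose $\epsilon$ so that $3\epsilon/\vartheta+3\epsilon/2<1/24$. If the conclusion fails, the set in question has a subset $\Omega$ of measure $\la^{-m/2-\epsilon}$. Put
\[
F=|\Omega|^{-1/2}\mathbf 1_\Omega\,v_1/|v_1|,\qquad w=\Sigma^2\B^\star F .
\]
Then $\|F\|_2=1$ and $\sa v_1,F\da\ge\la^{-3\epsilon/2}$, so that $\|\Sigma\B^\star F\|_2\gtrsim\la^{-3\epsilon/2}$. It follows that
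\[
\la^{-3\epsilon}\lesssim\sa\B w,F\da\lesssim\|w\|_p|\Omega|^{\frac12-\frac1p}\le\la^{-\mu(p)}\|w\|_p .
\]
Up to $O(\la^{-\infty})$, the function $w$ has spectrum in $[\la/2,2\la]$, and $\|w\|_2+\|(P-\la)w\|_2\lesssim1$. Theorem \ref{T:KN} gives a unit segment $\gamma_0$ with
\begin{equation}\label{big}
\|w\|_{L^2(\Tu_{\la^{-1/2}}(\gamma_0))}\gtrsim\la^{-3\epsilon/\vartheta}.
\end{equation}
Let $\gamma_k$ be the extension of $\gamma_0$ by $k$ at both ends, and let $\Tu=\Tu_{\la^{-1/6}}(\gamma_4)$.

We first show that little of $\Omega$ lies in $\Tu$. Let $\theta=\la^{-1/12}$, and take $\chi$ equal to $1$ on $N_\theta(\gamma_5)$ and supported in $N_{2\theta}(\gamma_5)$. For any $x$, the part of $\supp\chi\cap\supp b$ over the ball $B(x,\theta)$ has diameter $O(\theta)$, because $\supp b$ admits only one orientation of $\gamma_5$. Since $\theta\ll\la^{-\epsilon}$, this part is at distance at least $\theta$ from one of the sets $\Gamma_j$. For that $j$ we have $\Op(\chi)v_j(x)=O(\la^{-\infty})$. Thus
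\[
\min(|v_1|,|v_2|)\le\sum_{j=1,2}|(I-\Op(\chi))v_j|+O(\la^{-\infty}).
\]
Lemma \ref{L:tube} now gives $\la^{m/2-2\epsilon}|\Omega\cap\Tu|\lesssim\la^{-1/12}$, that is,
\begin{equation}\label{small}
\|\mathbf 1_{\Tu}F\|_2\lesssim\la^{3\epsilon/2-1/24}.
\end{equation}

Next let $\theta=\la^{-1/4}$, and take $\chi$ equal to $1$ on $N_\theta(\gamma_1)$ and supported in $N_{2\theta}(\gamma_1)$. By Lemma \ref{L:tube} with $\varrho=\la^{-1/3}$, the function $(I-\Op(\chi))w$ contributes $O(\la^{-1/24})$ to the norm in \eqref{big}. Trajectories issuing from $\supp\chi$ stay within $O(\la^{-1/4})$ of $\gamma_3$ for $|t|\le2$. Hence
\[
\Op(\chi)\Sigma^2\B^\star\mathbf 1_{M\setminus\Tu}=O(\la^{-\infty}),
\]
and \eqref{small} bounds $\|\Op(\chi)w\|_2$ by $C\la^{3\epsilon/2-1/24}$. This contradicts \eqref{big}.
\end{proof}

\section{Proof of Theorem A}\label{S:A}

The next result reduces \eqref{stri} to an inequality on the real line.

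\begin{proposition}\label{P:red}
Assume \textbf{\emph{(H)}}, and let $2<q\le q_c$ and $2\le r<\infty$. Suppose that the kernels
\begin{equation}\label{k}
k(t,s)=V(t,s)^{-(\frac12-\frac1q)}\,\mathbf 1_{\{|t-s|\ge1\}}
\end{equation}
define operators $L^{r'}(0,\infty)\to L^r(0,\infty)$ which are bounded uniformly over all geodesics. Then \eqref{stri} holds for this pair $(r,q)$, and
\begin{equation}\label{window}
\|\Pi_{\la,1/\log\la}\|_{2\to q}\le C\la^{\mu(q)}(\log\la)^{-1/r}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\epsilon$ be as in Proposition \ref{P:bil}. Set $\eta=\epsilon/(10(m+2))$, $\theta=\la^{-\eta}$ and $\mu=\mu(q)$, and take $T$ as in Section \ref{S:wave}. We shall use that $q\le6$, $q\mu=\frac m4(q-2)$ and $2\mu=\frac m2-\frac mq$. Time norms are taken over $[0,T]$.

Let $\|f\|_2=1$. Write $f=\Sigma h$, with $h$ in the range of $\Pi_{\la,1}$ and $\|h\|_2\le1$, and put $u(t)=e^{-itP}f$. Split $M$ into the sets
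\[
E_-(t)=\{|u(t)|\le\la^{m/4-\eta}\},\qquad E_+(t)=\{|u(t)|>\la^{m/4+\eta}\},
\]
and the remaining set $E_0(t)$.

\smallskip
\noindent\underline{Step 1: low and high values.} Since $\|u(t)\|_2=1$,
\begin{equation}\label{low}
\int_{E_-(t)}|u(t)|^q\le\la^{q\mu-\eta(q-2)},\qquad |E_+(t)|\le\la^{-m/2-2\eta}.
\end{equation}
Regard the sets $E_+(t)$ as fixed, and let $W(t)=\mathbf 1_{E_+(t)}e^{-itP}\Sigma$. By \eqref{sogge}, $\|W(t)W(s)^\star\|_{q'\to q}\lesssim\la^{2\mu}$. If $|t-s|\ge10$, then \eqref{crude}, \eqref{low} and H\"older's inequality give the better bound
\[
C\la^{m/2}e^{CT}\la^{-(m+4\eta)/q}\lesssim\la^{2\mu-\eta/2}.
\]
The resulting kernel in $(t,s)$ has norm $O(\la^{2\mu})$ from $L^{r'}$ to $L^r$, by Young's inequality. The $TT^\star$ argument yields
\begin{equation}\label{high}
\|\mathbf 1_{E_+}u\|_{L^r_tL^q_x}\lesssim\la^\mu .
\end{equation}

\smallskip
\noindent\underline{Step 2: decomposition into tubes.} Cover $S^*M$ by finitely many flow boxes, and divide the transversal of each box into cubes of side $\theta$. We obtain $O(\theta^{-2m})$ symbols $a_\nu$, smooth at scale $\theta$, with bounded overlap and with sum $1$ near $S^*M$. Each $a_\nu$ is supported within $C\theta$ of an orbit segment $\{\dot\gamma_\nu(s):|s|\le1\}$. Put $h_\nu=\Op(a_\nu)h$ and $u_\nu(t)=e^{-itP}\Sigma h_\nu$. Then
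\begin{equation}\label{orth}
u=\sum_\nu u_\nu+O(\la^{-\infty}),\qquad \sum_\nu\|h_\nu\|_2^2\lesssim1,
\end{equation}
the latter because the symbol of $\sum_\nu\Op(a_\nu)^\star\Op(a_\nu)$ is bounded in $S$.

The function $\Sigma h_\nu$ is localized in the $C\theta$-neighborhood $\Gamma_\nu$ of $\{\dot\gamma_\nu(s):|s|\le2\}$. Call $\nu$ and $\nu'$ \emph{neighbors} if $\operatorname{dist}(\Gamma_\nu,\Gamma_{\nu'})\le\theta$. Each $\nu$ has $O(1)$ neighbors, since an orbit of bounded length crosses the transversals a bounded number of times.

By Section \ref{S:app}, $u_\nu(t)$ is localized in the $Ce^{CT}\la^{-1/3}$-neighborhood of $\varphi_t(\Gamma_\nu)$. The flow distorts distances by at most $Ce^{CT}$. This has two consequences for $0\le t\le T$:
\begin{itemize}
\item[(a)] if $\nu,\nu'$ are not neighbors, then $u_\nu(t)$ and $u_{\nu'}(t)$ are localized in sets at distance at least $\la^{-2\eta}\ge\la^{-\epsilon}$;
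\item[(b)] $u_\nu(t)=X_tu_\nu(t)+O(\la^{-\infty})$, where $X_t$ is the cutoff associated with $\gamma_\nu$.
\end{itemize}

\smallskip
\noindent\underline{Step 3: intermediate values.} Fix $t$. Write $u=\sum_j\B_ju+O(\la^{-\infty})$, with a fixed finite number of operators $\B_j$ as in Section \ref{S:wave}. Given $x\in E_0(t)$, choose $j$ with $|\B_ju(x)|\gtrsim|u(x)|$, and then choose $\nu$ to maximize $|\B_ju_\nu(x)|$. There are two possibilities.

If the neighbors of $\nu$ account for a third of $|\B_ju(x)|$, then $|u(x)|\lesssim|\B_ju_\nu(x)|$. Otherwise some $\nu'$ which is not a neighbor of $\nu$ satisfies
\[
|\B_ju_\nu(x)|\ge|\B_ju_{\nu'}(x)|\gtrsim\theta^{2m}\la^{m/4-\eta}\gg\la^{m/4-\epsilon}.
\]
By (a) and Proposition \ref{P:bil}, the points of this second kind form a set of measure $O(\theta^{-4m}\la^{-m/2-\epsilon})$. On it $|u|\le\la^{m/4+\eta}$, so it contributes to $\int|u|^q$ at most
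\[
C\la^{q\mu+(q+4m)\eta-\epsilon}\le C\la^{q\mu-\epsilon/2}.
\]
Recall that $\B_j$ is bounded on $L^q$ and that $\ell^2\subset\ell^q$. Together with \eqref{low}, we obtain for some $c>0$
\begin{equation}\label{mid}
\|u(t)\|_{L^q(M\setminus E_+(t))}\lesssim\Big(\sum_\nu\|u_\nu(t)\|_q^2\Big)^{1/2}+\la^{\mu-c}.
\end{equation}

\smallskip
\noindent\underline{Step 4: a single tube.} Fix $\nu$, and let $U(t)=X_te^{-itP}\Sigma$. The operator $U(t)U(s)^\star$ is bounded on $L^2$, and its norm from $L^{q'}$ to $L^q$ is $O(\la^{2\mu})$ by \eqref{sogge}. For $|t-s|\ge10$ we interpolate the $L^2$ bound with \eqref{disp}. Altogether,
\[
\|U(t)U(s)^\star\|_{q'\to q}\lesssim\la^{2\mu}\big(\mathbf 1_{\{|t-s|\le10\}}+k(t,s)\big),
\]
where $k$ is the kernel \eqref{k} of $\gamma_\nu$. The hypothesis, the $TT^\star$ argument and (b) give
\[
\|u_\nu\|_{L^r_tL^q_x}\lesssim\la^\mu\|h_\nu\|_2+O(\la^{-\infty}).
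\]
Take the $L^r_t$ norm of \eqref{mid}, and use Minkowski's inequality, which applies because $r\ge2$. In view of \eqref{orth} and \eqref{high}, this proves \eqref{stri}.

\smallskip
\noindent\underline{Step 5: the short window.} Let $f$ be in the range of $\Pi_{\la,1/\log\la}$. The functions $f_l=(T(P-\la))^lf$ satisfy $\|f_l\|_2\le\|f\|_2$, and for $0\le t\le T$
\[
f=\sum_{l\ge0}\frac{(it/T)^l}{l!}\,e^{-it(P-\la)}f_l .
\]
Applying \eqref{stri} to each term gives $T^{1/r}\|f\|_q\lesssim\la^\mu\|f\|_2$, which is \eqref{window}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Since $(r,q)$ is admissible, $\frac12-\frac1q=\frac2{mr}$. By \eqref{HA} with $s_0=-1$,
\[
k(t,s)\le\frac{\tau'(t)^{1/r}\tau'(s)^{1/r}}{|\tau(t)-\tau(s)|^{2/r}} .
\]
Given $\psi\ge0$ on $(0,\infty)$, define $\Psi$ on $\tau((0,\infty))$ by $\Psi(\tau(t))=\psi(t)\tau'(t)^{-1/r'}$, and extend it by zero. Then $\|\Psi\|_{r'}=\|\psi\|_{r'}$, and
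\[
\iint k(t,s)\psi_1(t)\psi_2(s)\,dt\,ds\le\iint\frac{\Psi_1(a)\Psi_2(b)}{|a-b|^{2/r}}\,da\,db\le C_r\|\psi_1\|_{r'}\|\psi_2\|_{r'} .
\]
The last step is the Hardy--Littlewood--Sobolev inequality, valid because $2<r<\infty$. The constant does not depend on $\tau$. Proposition \ref{P:red} now gives \eqref{stri} and, since $1/r=\mu(q)$, also \eqref{mainA}.
\end{proof}

\section{Proof of Theorem B}\label{S:B}

By part (B) of Theorem \ref{T:V}, the assumption \textbf{(H)} holds and $k(t,s)\le Ce^{-c|t-s|}$ for every $q>2$. This kernel is bounded on $L^2(\R)$. Proposition \ref{P:red} with $r=2$ gives both conclusions. \qed

\section{Proof of Theorem C}\label{S:C}

We do not assume \textbf{(H)} in this section. We use the following standard facts about the equation $\mathcal Lw=0$, see \cite{Fo}. Its propagator is unitary on $L^2(\R^m)$ and preserves Schwartz functions. By duality, it therefore describes every distributional solution in $L^2_{\rm loc}(\R;L^2)$. The Wigner function of $w(s)$ is continuous, vanishes at infinity, and is transported by the linear flow of $z''+R(s)z=0$.

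\begin{proof}[Proof of \emph{(i)}$\Rightarrow$\emph{(ii)}]
Suppose that (ii) fails. Along a sequence $\la\to\infty$ there are then functions $u=u_\la$, with $\|u\|_2=1$ and spectrum in $[\la,\la+o(1)]$, such that $\|u\|_q\gtrsim\la^{\mu(q)}$. We shall pass to subsequences freely.

Since $\mu$ is affine in $1/q$, H\"older's inequality and \eqref{sogge} show that $\|u\|_p\gtrsim\la^{\mu(p)}$, where $p$ is the exponent in Theorem \ref{T:KN}. Hence there are geodesics $\gamma_\la$ such that $u$ has norm $\gtrsim1$ on $\Tu_{\la^{-1/2}}(\gamma_\la[0,1])$. We may assume that $\gamma_\la$, together with a parallel frame, converges to a geodesic $\gamma$.

Let $E_\la(s,y)$, $s\in\R$, be the Fermi map of $\gamma_\la$. Define
\[
w_\la^\pm(s,z)=\la^{-m/4}e^{\mp i\la s}u(E_\la(s,\la^{-1/2}z))\quad\text{for }|z|\le\la^{1/4},
\]
and $w^\pm_\la=0$ otherwise. These functions are bounded in $L^2(I\times\R^m)$ for every bounded interval $I$. Let $w^\pm$ be their weak limits.

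\smallskip
\noindent\underline{Step 1: one of $w^\pm$ is not zero.} Let $F$ be the restriction of $u$ to the tube $-1\le s\le2$, $|z|\le1$. Since $u=\Sigma h$ with $\|h\|_2\le1$,
\[
1\lesssim|\sa u,F\da|^2\le\sa\Sigma^2F,F\da .
\]
In the Fourier representation of $\Sigma^2$, remove the times $|t|\le\varepsilon$ by a smooth cutoff. This costs $O(\varepsilon)$, and the remaining operator has the kernel \eqref{hadloc}. Since $\|F\|_1^2\lesssim\la^{-m/2}$, the error term in \eqref{hadloc} contributes $o(1)$.

Consider two points of the tube with coordinates $(s,z)$ and $(s',z')$, where $|s-s'|$ is bounded below. By the first variation formula, $\la(d-|s-s'|)$ converges uniformly to a continuous function. Consequently
\[
\sa\Sigma^2F,F\da=\sum_\pm\sa K^\pm w_\la^\pm,w_\la^\pm\da+O(\varepsilon)+o(1),
\]
where $K^\pm$ have bounded, compactly supported kernels independent of $\la$. These operators are compact, so $w^+=w^-=0$ gives a contradiction for small $\varepsilon$. Reversing the orientation if necessary, we assume $w=w^+\ne0$.

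\smallskip
\noindent\underline{Step 2: $\gamma$ is closed.} We have $\|(\Delta_g+\la^2)u\|_2=o(\la)$. Pairing with beams and using \eqref{beam}, we find $\mathcal Lw=0$. In particular, $\|w(s)\|_2$ is a positive constant.

For each $j\in\mathbb N$ choose $\phi_j\in C_0^\infty((3j,3j+1)\times\R^m)$ of unit norm with $|\sa w,\phi_j\da|\ge\frac12\|w(0)\|_2$. Let $\Phi_j$ be the corresponding beam along $\gamma_\la$. Then $\|\Phi_j\|_2\to1$ and $\sa u,\Phi_j\da\to\sa w,\phi_j\da$. By Bessel's inequality, there are $j<l$ such that $|\sa\Phi_j,\Phi_l\da|\gtrsim1$ along a subsequence.

The supports of these two beams then meet in a set of measure $\gtrsim\la^{-m/2}$. Thus $\gamma_\la[3j,3j+1]$ contains two points, a fixed distance apart, which lie within $O(\la^{-1/2})$ of $\gamma_\la[3l,3l+1]$. It follows that $\dot\gamma_\la(s_1)$ is $O(\la^{-1/2})$-close to $\pm\dot\gamma_\la(s_2)$ for some $s_1,s_2$ in these two intervals. The minus sign is impossible, since in the limit it would force $\dot\gamma$ to vanish at the midpoint of $s_1$ and $s_2$. Hence there are $L_\la\to L>0$ with
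\[
\operatorname{dist}(\dot\gamma_\la(L_\la),\dot\gamma_\la(0))=O(\la^{-1/2}),
\]
and $\gamma$ has period $L$.

\smallskip
\noindent\underline{Step 3: $\gamma$ is stable.} Adjust $L_\la$ so that $\gamma_\la(L_\la)$ lies in the slice $s=0$ of the Fermi chart. Its position and direction there are described by some $\omega\in\R^{2m}$ with $\omega=O(\la^{-1/2})$, and its frame by an orthogonal matrix $O_\la$. For $|s|<1$ write
\[
E_\la(s+L_\la,y)=E_\la(s',y').
\]
The pair $(s',y')$ is a smooth function of $(s,y,\omega)$, uniformly in $\la$, and it equals $(s,O_\la y)$ when $\omega=0$. Moreover $s'-s=O(|\omega|^2)$ when $y=0$. Therefore, up to terms of order three in $(y,\omega)$, the difference $s'-s$ is the sum of a quadratic form in $\omega$ and a bilinear form in $(\omega,y)$. Up to terms of order two, $y'-O_\la y$ is linear in $\omega$.

Set $y=\la^{-1/2}z$. We may assume that $\la^{1/2}\omega$, $O_\la$ and $e^{i\la L_\la}$ converge. Passing to the weak limit, we obtain
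\[
w(s+L,z)=e^{i(\alpha(s)+\sa\beta(s),z\da)}\,w(s,Oz+z_0(s)),\qquad |s|<1,
\]
with continuous $\alpha,\beta,z_0$, where $O$ is the holonomy of $\gamma$.

Let $J$ be the flow map of the Jacobi equation from time $0$ to time $L$. The last identity at $s=0$ shows that the Wigner function $W$ of $w(0)$ is invariant under an affine map of $\R^{2m}$ with linear part $(O\oplus O)J$. This linear part is the linearized Poincar\'e map of $\gamma$ over the period $L$. For small $c>0$ the invariant set $\{|W|\ge c\}$ is compact and has nonempty interior. All powers of the Poincar\'e map are therefore bounded, and (i) fails.
\end{proof}

\begin{proof}[Proof of \emph{(ii)}$\Rightarrow$\emph{(i)}]
Let $\gamma$ be stable, with primitive period $L$. Its Poincar\'e map lies in a compact subgroup of the symplectic group, and so it fixes a positive complex Lagrangian subspace. The associated Gaussian solution of $\mathcal L\phi=0$ satisfies $\phi(s+L,z)=e^{i\alpha}\phi(s,Oz)$.

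When $\la L+\alpha\in2\pi\mathbb Z$, the corresponding beam closes up. It defines a function $\Phi$ on $M$ with $\|\Phi\|_2\approx1$, which has norm $\gtrsim1$ on a tube of radius $\la^{-1/2}$. By \eqref{beam}, $\|(P-\la)\Phi\|_2\lesssim\la^{-1/2}$. Projecting onto the spectral window $[\la-\la^{-1/4},\la+\la^{-1/4}]$ changes $\Phi$ by $o(1)$ in $L^2$. H\"older's inequality on the tube shows that the projection has $L^q$ norm $\gtrsim\la^{\mu(q)}$. Hence (ii) fails.
\end{proof}

\section{Large-time behavior of the volume function}\label{S:vol}

\begin{lemma}\label{L:gram}
Let $Z''+RZ=0$ on an interval where $Z$ is invertible and $Z'Z^{-1}$ is symmetric. With $Q$ as in \eqref{gram},
\begin{equation}\label{factor}
Y(t,s)=Z(t)\,Q(t,s)\,Z(s)^\star .
\end{equation}
Moreover, \eqref{HA} holds on this interval with $\tau'=|\det Z|^{-2/m}$.
\end{lemma}

\begin{proof}
Write $U=Z'Z^{-1}$. Differentiating in $t$, we find
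\[
(ZQ)'=Z'Q+(Z^\star)^{-1},\qquad (ZQ)''=Z''Q+(U-U^\star)(Z^\star)^{-1}=-RZQ .
\]
The right-hand side of \eqref{factor} thus solves \eqref{jacobi}. By Minkowski's determinant inequality, $\det^{1/m}$ is superadditive on positive matrices. For $t>s$ this gives
\[
(\det Q(t,s))^{1/m}\ge\int_s^t|\det Z|^{-2/m}=\tau(t)-\tau(s).
\]
Taking determinants in \eqref{factor} proves \eqref{HA} for $t>s$. The same formula shows that $V$ is symmetric.
\end{proof}

Suppose in addition that $\|Z'Z^{-1}\|\le C$ on $[s,t]$, and that $t\ge s+1$. Then $\log\tau'$ is Lipschitz, so $\tau(t)-\tau(s)\gtrsim\max(\tau'(s),\tau'(t))$. From \eqref{HA} we obtain
\begin{equation}\label{ratio}
V(t,s)\gtrsim\max\Big(1,\frac{|\det Z(t)|}{|\det Z(s)|}\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:V}]
For (A), apply Lemma \ref{L:gram} to $Z=Y(\cdot,s_0)$. This matrix is invertible on $(s_0,\infty)$ by \textbf{(H)}. The Wronskian $Z^\star Z'-(Z')^\star Z$ is constant and vanishes at $s_0$, so $Z'Z^{-1}$ is symmetric.

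For (B), recall from \cite{Kl,Eb} that an Anosov geodesic flow has no conjugate points, and that its unstable bundle is continuous, Lagrangian and transversal to the vertical. The unstable Jacobi fields thus form an invertible solution $Z$ on $\R$, with $Z'Z^{-1}$ symmetric and uniformly bounded. The Anosov property then gives $|Z(t)\xi|\ge ce^{c(t-s)}|Z(s)\xi|$ for $t\ge s$. Now \eqref{ratio} proves \eqref{HB}.
\end{proof}

The following bounds were used in Section \ref{S:wave}. On the universal cover $\tilde M$, we write $d(\tilde x,\tilde y)$ for the distance, and $V(\tilde x,\tilde y)$ for the volume function of the segment joining the two points.

\begin{lemma}\label{L:V}
Assume \textbf{\emph{(H)}}. For $|t-s|\ge1$,
\[
c\le V(t,s)\le Ce^{C|t-s|},\qquad |\partial_t\log V|+|\partial_s\log V|\le C .
\]
As a function of $\dot\gamma(t)$, for fixed $t-s$, the quantity $V(t,s)$ has Lipschitz constant $Ce^{C|t-s|}$. On $\tilde M$, where $d\ge1$, we have $|\nabla^2_{\tilde x}d|\le C$ and $|\nabla_{\tilde x}V|\le Ce^{Cd}$.
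\end{lemma}

\begin{proof}
The Riccati comparison for manifolds without conjugate points \cite{Eb} gives $\|\partial_tY\,Y^{-1}\|\le C$ for $|t-s|\ge1$. This matrix is the Hessian of the distance, and its trace is $\partial_t\log V$. The bound for $\partial_s\log V$ follows by symmetry. The lower bound for $V$ is \eqref{ratio} with $Z=Y(\cdot,s-1)$.

The upper bound and the Lipschitz estimate follow from Gronwall's inequality. Finally, $\|Y^{-1}\|\le\|Y\|^{m-1}/V\le Ce^{Cd}$. This controls the derivative in $\tilde x$ of the direction of the segment, and hence $\nabla_{\tilde x}V$.
\end{proof}

\section{Examples and final comments}\label{S:ex}

\begin{example}[Sharpness of Theorem A]
On $\R^n/2\pi\mathbb Z^n$ let $\la\in\mathbb N$ and $N=(\la/\log\la)^{1/2}$. The function
\[
f(x)=e^{i\la x_n}\sum_{k\in\mathbb Z^m,\ |k|\le N}e^{i\sa k,x'\da}
\]
lies in the range of $\Pi_{\la,1/\log\la}$. It satisfies $\|f\|_2\approx N^{m/2}$, and $|f|\approx N^m$ where $|x'|\le c/N$. Hence $\|f\|_q\gtrsim(\la/\log\la)^{\mu(q)}\|f\|_2$.
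\end{example}

\begin{example}[Sharpness of Theorem B]
On every manifold, \eqref{sogge} is attained along a sequence of $\la$, see \cite{So4}. Split the unit window into $O(\log\la)$ shorter ones. By orthogonality and Cauchy--Schwarz, one of them has norm $\gtrsim\la^{\mu(q)}(\log\la)^{-1/2}$.
\end{example}

\begin{example}[Curvature of both signs]
Gulliver \cite{Gu} constructed Anosov metrics with regions of positive curvature. Donnay and Pugh \cite{DP} found closed surfaces in $\R^3$ with Anosov geodesic flow, and these necessarily have such regions. Theorem B applies to all of them. Their products with a circle satisfy \textbf{(H)}, are not Anosov, and fall under Theorem A.
\end{example}

\begin{example}[Generic surfaces]
By \cite{CM}, every metric in a $C^2$-open and dense set on a closed surface is Anosov or has an elliptic closed geodesic. For such metrics and $2<q\le6$, the window $1/\log\la$ therefore yields either the largest possible gain $(\log\la)^{-1/2}$, or no gain at all along a sequence of $\la$. The second alternative follows from the beams in Section \ref{S:C}.
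\end{example}

Theorem C leaves out $q=q_c$, where concentration at a point also saturates \eqref{sogge}. Its negative half concerns quasimodes: we do not claim that a stable closed geodesic carries exact eigenfunctions.

\section{Appendix}\label{S:app}

We state here the known analytic results used above.

\subsection{Semiclassical calculus}
See \cite{Zw} and \cite[Sec.~3]{DG}. The class $S$ consists of the symbols supported in $\{\frac12<|\xi|<2\}$ which satisfy $|\partial^\alpha a|\le C_\alpha\la^{|\alpha|/3}$. We quantize them with parameter $1/\la$, using the standard quantization in a fixed finite atlas. The operators $\Op(a)$ are uniformly bounded on $L^2$. Modulo $O(\la^{-\infty})$, products and adjoints of such operators are of the same type, with symbols supported in the intersection of the supports. By Egorov's theorem, so is $e^{-itP}\Op(a)e^{itP}$ for $|t|\le2$, with symbol supported in $\varphi_t(\supp a)$.

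A function $v$ of bounded $L^2$ norm is \emph{localized in} $\Gamma$ if $v=\Op(a)v+O(\la^{-\infty})$, in every $C^k$ norm, whenever $a\in S$ equals $1$ on the $\la^{-1/3}$-neighborhood of $\Gamma$. The range of $\Sigma$ is localized in $S^*M$.

If $v$ is localized in $\Gamma$ and $|t|\le T$, then $e^{-itP}v$ is localized in the $Ce^{CT}\la^{-1/3}$-neighborhood of $\varphi_t(\Gamma)$. To see this, iterate Egorov's theorem over unit time steps. The neighborhood grows by a fixed factor at each step, and the $O(\log\la)$ errors add up because $e^{-itP}$ is unitary.

Suppose that $a$ is smooth at scale $\theta\ge\la^{-1/3}$, and that its support meets each fiber in a set of diameter $O(\theta)$. Integration by parts bounds the kernel of $\Op(a)$ by
\begin{equation}\label{kernel}
C_N(\la\theta)^n\big(1+\la\theta\,d(x,y)\big)^{-N}\qquad\text{for every }N .
\end{equation}
In particular, $\Op(a)$ is uniformly bounded on $L^p$ for $1\le p\le\infty$.

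\subsection{The Hadamard parametrix}
Assume \textbf{(H)}. For $10\le t\le\log\la$, the kernel of $\Sigma^2e^{-it(P-\la)}$ at $(x,y)$ is
\begin{equation}\label{had}
\la^{m/2}\sum_{\tilde y}e^{i\la d(\tilde x,\tilde y)}\,V(\tilde x,\tilde y)^{-1/2}\,\beta\big(d(\tilde x,\tilde y)-t\big)+O\big(\la^{(m-1)/2}e^{Ct}\big).
\end{equation}
Here $\tilde x$ is a lift of $x$, the sum runs over the lifts of $y$, and $\beta\in C_0^\infty(-2,2)$ depends only on $\sigma$ and $n$. This is the leading term of B\'erard's expansion of $\cos(tP)$ on $\tilde M$ \cite{Be}, whose first coefficient is $(V/d^m)^{-1/2}$. The exponential bounds for the other coefficients and for the remainder under \textbf{(H)} are in \cite{Be,Bon}; see also \cite{Ke}.

On any compact manifold, let $\hat\psi$ be smooth with compact support in $\{0<|t|<2\}$. Then the kernel of $\psi(P-\la)$ is
\begin{equation}\label{hadloc}
\la^{m/2}\sum_\pm e^{\pm i\la d(x,y)}\beta_\pm(x,y)+O\big(\la^{(m-1)/2}\big),
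\end{equation}
where $\beta_\pm$ are smooth and supported in $\{0<d(x,y)<2\}$, see \cite[Sec.~5.1]{So4}.

\subsection{The Kakeya--Nikodym estimate}
We need only the following consequence of the main theorem of Blair and Sogge in \cite{BS1}. It involves no hypothesis on the curvature.

\begin{theorem}\label{T:KN}
There exist $p\in(2,q_c)$ and $\vartheta,C>0$ with the following property. If $w$ has spectrum in $[\la/2,2\la]$ and $\|w\|_2+\|(P-\la)w\|_2\le1$, then
\[
\|w\|_p\le C\la^{\mu(p)}\sup_\gamma\|w\|_{L^2(\Tu_{\la^{-1/2}}(\gamma))}^{\vartheta},
\]
where the supremum is over all geodesic segments of unit length.
\end{theorem}

\end{document}
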